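# The Decay of Passive Scalars in the Random Sine Flow: From the Batchelor scale to a unique statistical eigenmode

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a diffusive scalar stirred on the 2D torus by alternating sine shears with fixed amplitudes $A,B$ and random phases. Diffusion acts either in pulses or continuously. In both cases we prove that the decay rate per iteration is at most $(A^2+B^2)/8+o(1)$ as the diffusivity vanishes. This is the Batchelor scale bound, previously known for chaotic stirring that is white in time. We also prove that the statistical eigenmode seen in simulations exists and is unique, apart from a countable set of amplitudes. Every initial field is almost surely attracted to it exponentially fast, and the moments decay at rates $\alpha_n=n\alpha_1$.

## I. Introduction

Batchelor [1] argued that a smooth flow can sharpen a scalar of diffusivity $\kappa$ only down to a length of order $\kappa^{1/2}$. In a bounded domain this suggests exponential decay, at a rate that stays finite as $\kappa\to0$. Pierrehumbert [2] observed that the decay is accompanied by a persistent pattern, the "strange eigenmode". Sukhatme and Pierrehumbert [3] gave numerical evidence that random flows have such an eigenmode in a statistical sense, with self similar pdf's and normally scaling moments.

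The scalar $\phi$ has zero mean on the torus $[0,2\pi]^2$ and obeys
$$\dot\phi+\vec u\cdot\nabla\phi=\kappa\nabla^2\phi. \tag{1}$$
Iteration $t$ consists of two stages of unit duration, with velocities
$$(A\sin(y-p_t),\,0),\qquad (0,\,B\sin(x-q_t)). \tag{2}$$
Here $A,B>0$, and the phases are independent and uniform. We call this the *continuous* model. In the *pulsed* model both stages are run without diffusion and are followed by $e^{\kappa\nabla^2}$. For $A=4$, $B=1$ the latter is the random map of [3], with the heat kernel in place of lattice smoothing.

Let $\phi_t=S_t\phi_0$ be the field after $t$ iterations, $\|\cdot\|$ the $L^2$ norm and $\langle\cdot\rangle$ the spatial average. Define
$$\lambda=-\lim_{t\to\infty}t^{-1}\log\|S_t\|,\qquad \alpha_n=-\lim_{t\to\infty}t^{-1}\log\langle|\phi_t|^n\rangle. \tag{3}$$
By Kingman's theorem $\lambda$ is nonrandom and equals $-\lim t^{-1}\mathbb E\log\|S_t\|$, but it could be infinite. Does it stay bounded as $\kappa\to0$? Does a single pattern take over at long times?

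Much is known about the first question from asymptotic theory and simulation [4]. On the rigorous side, the flow (2) mixes exponentially [5], and Cooperman, Iyer and Son [6] bound $\lambda$ from *below* independently of $\kappa$. The opposite bound is called the Batchelor scale conjecture. Hairer, Punshon-Smith, Rosati and Yi [7] proved $\lambda\le C\kappa^{-q}$ for stochastic Navier–Stokes flows. Uniform bounds were obtained by Chemnitz and Chemnitz [8] and by Stacy [9]. Their velocities are white in time, and their proofs rest on Itô's formula.

The closest result on the second question is due to Punshon-Smith and Rosati [10]. For Navier–Stokes flows with Gaussian forcing of every Fourier mode, they prove that the normalized scalar has a unique stationary law and that all initial fields share one decay rate. They give no rate of convergence.

The flow (2) is bounded, has a nonzero correlation time, and uses two random numbers per iteration. We prove three statements about it.

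**(I) The decay rate.** *For all $A,B>0$,*
$$\lambda\le\frac{A^2+B^2}{8}+2\kappa\quad\text{(pulsed)},\qquad \limsup_{\kappa\to0}\lambda\le\frac{A^2+B^2}{8}\quad\text{(continuous)}. \tag{4}$$
*The second bound is locally uniform in $A,B$.*

Thus $\lambda<\infty$ for every $\kappa$ in the pulsed model and for small $\kappa$ in the continuous one. The next two statements hold in either model whenever $\lambda<\infty$.

**(II) The moments.** *If the parameters are nonresonant (Section II A), then for each $\phi_0\ne0$, almost surely $\alpha_n=n\lambda$ for all $n>0$.* The pulsed model with $A=4$, $B=1$ is nonresonant for every $\kappa$.

**(III) The eigenmode.** *Fix $\kappa$ and $B/A$, and exclude a countable set of $A$. There are $c>0$ and a stationary ergodic sequence of smooth unit fields $\chi_t$, determined up to sign by the phases up to time $t$, with the following property. For each $\phi_0\ne0$, almost surely*
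$$\min_\pm\big\|\,\phi_t/\|\phi_t\|\pm\chi_t\,\big\|_{C^m}=O(e^{-ct})\quad\text{for every }m. \tag{5}$$

Section II derives (II) and (III) from $\lambda<\infty$. Section III, which uses only the notation of Section II, proves (I). We end with a discussion of what remains open.

## II. The Eigenmode

### A. The Random Eigenvalue Problem

#### 1. Useful properties of the propagator

Let $\mathcal H$ be the space of real mean zero $L^2$ fields, with Fourier modes $e_k$, $k\ne0$. Let $T$ be the propagator of one iteration with zero phases, and let $\tau_a$ be translation by $a$. With $\omega_t=(q_t,p_t)$ and $T_a=\tau_aT\tau_{-a}$ we have $S_t=T_{\omega_t}\cdots T_{\omega_1}$. We extend the sequence $\omega$ to $t\in\mathbb Z$ and denote its shift by $\vartheta$.

Both $T$ and $T^*$ are injective compact contractions. They map $\mathcal H$ boundedly into functions analytic in a strip. For the continuous model this follows from the energy estimate with a Fourier weight $e^{b|k|}$, where $b$ grows linearly in time.

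A horizontal shear conserves $k_1$. Its action on $g_l=\hat\phi(k_1,l)$ is a positive multiple of $G(Ak_1)$, where
$$G(a)=e^L,\qquad (Lg)_l=-\kappa l^2g_l+\tfrac a2(g_{l+1}-g_{l-1}). \tag{6}$$
In the pulsed model the term with $\kappa$ is absent and $G_{lm}(a)=J_{m-l}(a)$. In both models $T_{lk}$ is a positive multiple of $G_{l_1k_1}(Bl_2)\,G_{l_2k_2}(Ak_1)$.

We call the parameters *nonresonant* if no entry of $G(jA)$ or $G(jB)$ vanishes for any integer $j\ne0$. Each entry is entire in $a$, with a nonzero coefficient of $a^{|l-m|}$. Hence at fixed $\kappa$ only countably many amplitudes are excluded. The nonzero zeros of $J_m$ are transcendental [11], so algebraic amplitudes are nonresonant in the pulsed model. We assume nonresonance in this section.

A *word* is an operator $\gamma=\tau_{a_0}T\tau_{a_1}\cdots T\tau_{a_N}$ with $N\ge1$. For nonzero $\xi,f\in\mathcal H$,
$$(\xi,\ \tau_{a_0}T\tau_{a_1}T\tau_{a_2}f)\ne0\quad\text{for almost all }(a_0,a_1,a_2). \tag{7}$$
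Indeed, the left side is analytic, and its Fourier coefficients are $\overline{\hat\xi(l)}\,T_{lk'}T_{k'k}\hat f(k)$. Given $l$ and $k$, take $k'=(l_1,k_2)$ and replace any zero coordinate by $1$. Then $T_{lk'}T_{k'k}\ne0$.

#### 2. The moments

We use the multiplicative ergodic theorem for injective compact operators [12]. When $\lambda<\infty$ it gives a measurable equivariant splitting $\mathcal H=E(\omega)\oplus F(\omega)$, with $d=\dim E$ finite. All singular values of $S_t|_E$ are $e^{-\lambda t+o(t)}$, while $\|S_t|_F\|\le e^{-\lambda't+o(t)}$ for some $\lambda'>\lambda$.

The space $F$ consists of the fields that decay faster than the rate $\lambda$. It therefore depends only on $\omega_1,\omega_2,\dots$, and its law is translation invariant. Consequently $\mathbb P(\phi_0\in F)=\mathbb P(\tau_aS_2\phi_0\in F')$, where $a$ is uniform and $F'$ is an independent copy of $F$. By (7) this probability is zero, so $\|\phi_t\|=e^{-\lambda t+o(t)}$.

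Smoothing gives $\|\phi_t\|_\infty\le C\|\phi_{t-1}\|$, so the supremum has the same rate. For $n\ge2$ the $L^n$ norm lies between these two norms. For $n<2$ we use
$$\|\phi_t\|^2\,\|\phi_t\|_\infty^{n-2}\le\langle|\phi_t|^n\rangle\le\|\phi_t\|^n.$$
This proves (II).

If $d=1$, let $\chi_t$ span $E(\vartheta^t\omega)$. The $F$ component of $\phi_t$ is exponentially small relative to the $E$ component. Smoothing in the last iteration extends this to $C^m$, which is (5). It remains to show that $d=1$ and that $E$ is determined by the past.

### B. The Dimension of the Slowest Subspace

Let $\mathcal S$ be the norm closure of the real multiples of words. It is a semigroup. Put $R_t=T_{\omega_0}\cdots T_{\omega_{1-t}}=S_t(\vartheta^{-t}\omega)$. By Kingman's theorem, $R_t$ and its restriction to $F$ have the same decay rates as for $S_t$.

Choose an event $\Omega_0$ of positive probability on which the projection $P$ onto $E$ along $F$ stays in a norm compact set. Call $t$ a *return* if $\vartheta^{-t}\omega\in\Omega_0$. Along returns, $R_t/\|R_t\|$ differs by $o(1)$ from $R_tP(\vartheta^{-t}\omega)/\|R_t\|$. The latter operators have range in $E(\omega)$, and their adjoints map the unit ball into a fixed compact set. The sequence is therefore precompact, and its limit points are nonzero elements of $\mathcal S$ with range in $E(\omega)$.

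In particular, the least rank $d_*$ of a nonzero element of $\mathcal S$ is finite. The first two steps below adapt the Furstenberg and Guivarc'h–Raugi theory of random matrices [13]. The last two verify its rank one hypothesis for our flow.

#### 1. Rank one implies $d=1$

We have $\|\phi_t\|_{H^1}/\|\phi_t\|\le C\|\phi_{t-1}\|/\|\phi_t\|$. The logarithm of the last ratio is nonnegative and has time average $\lambda$. Hence the time averaged laws of the direction of $\phi_t$ are tight, and there is a stationary law $\mathfrak m$ on lines in $\mathcal H$. By averaging we make it translation invariant. By (7) it gives no mass to any proper closed subspace. The image law $M\mathfrak m$ is thus defined, and is weakly continuous in the operator $M\ne0$.

For bounded continuous $f$, the sequence $Y_t=\int f\,d(R_t\mathfrak m)$ is a bounded martingale. It converges, and $\sum_t\mathbb E(Y_{t+N}-Y_t)^2<\infty$. So almost surely $\int f\,d(R_t\gamma\mathfrak m)-Y_t\to0$ for almost every product $\gamma$ of $N$ propagators. Apply this to a countable separating family of $f$. Then all limit points $M$ of $R_t/\|R_t\|$ give the same law $M\mathfrak m$, and $M\gamma\mathfrak m=M\mathfrak m$. By continuity and translation invariance,
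$$MX\mathfrak m=M\mathfrak m\qquad\text{for all }X\in\mathcal S\text{ with }MX\ne0.$$

Suppose $d_*=1$. By (7) we can choose such an $X$ of rank one. Then $M\mathfrak m$ is a point mass, so $M$ has rank one. Its range is an equivariant line $\chi(\omega)\subset E(\omega)$, which depends only on the past and has law $\mathfrak m$.

The adjoint operators satisfy the same hypotheses, and give an equivariant line $\chi^*(\omega)$ depending only on the future. We represent both lines by unit vectors. By independence $(\chi,\chi^*)\ne0$, and we shrink $\Omega_0$ so that $|(\chi,\chi^*)|\ge c>0$ on it.

Take returns along which $R_t/\|R_t\|\to(\xi,\cdot)\chi(\omega)$. Applying the adjoints to $\chi^*(\omega)$ shows that $\chi^*(\vartheta^{-t}\omega)\to\pm\xi$. Therefore
$$\|R_t\chi(\vartheta^{-t}\omega)\|\ge(c-o(1))\|R_t\|.$$
If $d\ge2$, the rank one limit also gives $|\det(R_t|_E)|=o(\|R_t\|^d)$. The backward Birkhoff sums of
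$$\log|\det(T_{\omega_1}|_E)|-d\log\|T_{\omega_1}\chi\|$$
then tend to $-\infty$ along returns.

Both logarithms are nonpositive, with time averages $-d\lambda$ and $-\lambda$. This function is thus integrable with mean zero. Atkinson's theorem [14] states that, for almost every starting point in $\Omega_0$, the sums of such a function lie in $[-1,1]$ at infinitely many returns. This contradiction proves $d=1$.

#### 2. Higher rank implies a hidden pair

Suppose $d_*\ge2$, and let $M\in\mathcal S$ have rank $d_*$. By (7) some word has $M\gamma M\ne0$. This operator also has rank $d_*$, so $M\gamma$ has exactly $d_*$ nonzero eigenvalues. By approximation there is a word $\gamma_0$, with translations in $2\pi\mathbb Q^2$, which has $d_*$ eigenvalues larger in modulus than all the others. Let $P_0$ be their spectral projection and $E_0$ its range.

Consider the elements of $\mathcal S$ with $X=P_0XP_0$. They include the limit points of $\gamma_0^N/\|\gamma_0^N\|$. By minimality the nonzero ones are invertible on $E_0$, so compactness gives $\|X\|^{d_*}\le C|\det(X|_{E_0})|$. Those with $|\det|=1$ form a compact semigroup of invertible matrices, and hence a compact group. It follows that $P_0\in\mathcal S$. It also follows that every $P_0\gamma P_0$ is a multiple of an isometry for one inner product $Q_0$ on $E_0$.

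Regard $Q=Q_0(P_0\cdot,P_0\cdot)$ as a linear functional on complex symmetric two-point tensors. Its kernel in $\mathrm{Sym}^2E_0$ is nonzero and invariant under $\gamma_0^{\otimes2}$, so it contains an eigenvector $Z$. We obtain
$$\gamma_0^{\otimes2}Z=\mu Z,\qquad Q\gamma_0^{\otimes2}=\mu'Q,\qquad Q(\gamma^{\otimes2}Z)=0\ \text{ for every word }\gamma, \tag{8}$$
with $Z,Q,\mu,\mu'$ all nonzero. We call any such solution a *hidden pair*.

#### 3. Continuation to weak shears

Replace $(A,B)$ by $(\epsilon A,\epsilon B)$. Then $T(\epsilon)$ is an entire family of compact operators. In the continuous model this follows from the Dyson series. In the pulsed model, row $l$ has norm at most $e^{C|l|-\kappa|l|^2}$, locally uniformly in $\epsilon$.

Suppose (III) fails for uncountably many $\epsilon$. Then one choice of translations in $\gamma_0$ gives hidden pairs for uncountably many $\epsilon$. We show that hidden pairs persist as $\epsilon\to0$, with eigenvalues bounded away from zero.

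Let $\Sigma\subset\mathbb C\times(\mathbb C\setminus0)$ be the set of $(\epsilon,\zeta)$ for which (8) has a solution with $\mu\mu'=\zeta$. Locally $\mu$ and $\mu'$ are bounded above and below, so $Z$ and $Q$ lie in the ranges of holomorphic spectral projections of finite rank. There (8) is a system of holomorphic equations in $\epsilon,\mu,\mu'$ and the lines $[Z],[Q]$. The image of an analytic set under a proper holomorphic map is analytic (Remmert's theorem), so $\Sigma$ is analytic.

The fibres of $\Sigma$ consist of eigenvalues of $\mathcal G(\epsilon)=\gamma_0^{\otimes4}$ and are discrete. Since $\Sigma$ is uncountable, it has a nonempty one dimensional part $\Sigma_1$. Put
$$u(\epsilon)=\log\max\{|\zeta|:(\epsilon,\zeta)\in\Sigma_1\},$$
with $u=-\infty$ on empty fibres. This function is upper semicontinuous. Where finite, it is locally the logarithm of the largest root modulus of a monic polynomial with holomorphic coefficients. Hence it is subharmonic. Therefore $U(\rho)=\max_{|\epsilon|=\rho}u$ is finite and convex in $\log\rho$, and $U(\rho)\ge j\log\rho$ for some integer $j\ge1$ and all small $\rho$.

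The operator $\mathcal G(0)$ is diagonal, with entries of modulus $e^{-b|l|^2}$, where $l\in\mathbb Z^8$ and $b>0$. Each Taylor coefficient of $\mathcal G$ is banded, with row $l$ bounded by $Ce^{C|l|-b|l|^2}$. This is because each power of $\epsilon$ moves one wavenumber by one unit.

Let $|\zeta|=e^{-b(N+1/2)}\ge|\epsilon|^j$ with $N$ an integer. Expanding to order $j$ gives
$$\|(\zeta-\mathcal G(0))^{-1}(\mathcal G(\epsilon)-\mathcal G(0))\|\le C|\epsilon|\Big(1+\sup_l e^{C|l|}\min\big(1,|\epsilon|^{-j}e^{-b|l|^2}\big)\Big).$$
The supremum is at most $\exp\big(C\sqrt{\log(1/|\epsilon|)}\big)$, so the right side tends to zero. Such a $\zeta$ is therefore not an eigenvalue. For small $\rho$ the continuous function $U$ cannot cross any level $-b(N+\frac12)$, so it is bounded below.

We thus have hidden pairs along a sequence $\epsilon\to0$ with $\mu,\mu'$ bounded below. By compactness, a subsequence of the normalized pairs converges to nonzero eigenvectors $\bar Z,\bar Q$ of a compact diagonal operator. Their eigenvalues are nonzero, so they involve finitely many modes.

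#### 4. Weak shears admit no hidden pair

As in [10], we combine the shears with the Laplacian to generate a large Lie algebra. Let $\Pi_K$ project onto pairs of modes with $k+k'=K$. Fourier analysis of (8) in the translations gives
$$Q\,\Pi_{K_0}T^{\otimes2}\Pi_{K_1}\cdots T^{\otimes2}\Pi_{K_N}Z=0.$$
Let consecutive $K$'s be equal or nearest neighbours. Divide by one power of $\epsilon$ for each change of $K$, and pass to the limit.

A factor with no change becomes $e^{-b'W}$, where $W=|k|^2+|k'|^2$ and $b'$ is $\kappa$ or $2\kappa$. A factor with a change moves one mode by one unit. Its coefficient is $k_1$ for a vertical move and $k_2$ for a horizontal move, multiplied by a nonzero function of the initial and final values of $W$.

On finitely many modes, polynomials in $e^{-b'W}$ without constant term give the projections onto the levels of $W$. The change in $W$ identifies the starting coordinate of the move. We can therefore isolate the operators $X\otimes1+1\otimes X$, where $X$ is any of
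$$X_b^\pm e_k=k_1\delta_{k_2,b}\,e_{k\pm(0,1)},\qquad Y_a^\pm e_k=k_2\delta_{k_1,a}\,e_{k\pm(1,0)}\qquad(a,b\in\mathbb Z).$$
Thus $\bar Q$ annihilates $\bar Z$ and all its images under products of these operators.

The Lie algebra $\mathfrak g$ generated by the $X_b^\pm,Y_a^\pm$ is closed under transposition. In terms of matrix units,
$$[X_b^+,Y_a^+]=(b-a)\,E_{(a+1,b+1),(a,b)}.$$
Hence there is a maximal set $\mathcal K$ of modes, containing $(0,1),(1,2),(2,3)$, such that $E_{kl}\in\mathfrak g$ for all distinct $k,l\in\mathcal K$.

Suppose a generator has $X_{k'k}\ne0$ with $k\in\mathcal K$ and $k'\notin\mathcal K$. For distinct $k,l,m\in\mathcal K$ we have $[[X,E_{kl}],E_{lm}]=X_{k'k}E_{k'm}$, which contradicts maximality. The generators connect all nonzero modes, so $\mathcal K=\mathbb Z^2\setminus0$.

Thus $\mathfrak g$ contains all traceless matrices on any finite set of modes. These act irreducibly on symmetric two-point tensors, which forces $\bar Q=0$. This contradiction proves (III).

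### C. Physical Interpretation

Two scalars released into the same realization of the flow become proportional to each other exponentially fast. The eigenmode is this common pattern. It changes at every iteration, but it is fixed by the history of the stirring.

By (5), the law of the normalized field converges, up to sign, to $\mathfrak m$, which is therefore the only stationary law. The pdf of $|\phi_t|/\|\phi_t\|$ approaches that of $|\chi_t|$. Its time average and its ensemble average converge to one limit, independent of $\phi_0$. This is the precise sense in which the pdf's are self similar.

## III. The Decay Rate

Following the logarithm of a few Fourier modes is the idea of [8,9]. Rowan [15] averages such a logarithm over a random phase, using Jensen's formula, in a dynamo designed so that only three powers of the phase occur. In our problem all positive and negative powers occur. We will see that a *pair* of adjacent modes still obeys a Jensen inequality.

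Put
$$\Phi(\phi)=\tfrac12\log\big(|\hat\phi(1,1)|^2+|\hat\phi(1,0)|^2+|\hat\phi(0,1)|^2\big).$$
Our aim is to show, for every $\phi$, that a horizontal stage $\phi\mapsto\phi'$ satisfies
$$\mathbb E_p\,\Phi(\phi')\ge\Phi(\phi)-A^2/8-\eta. \tag{9}$$
Here $\eta=0$ without diffusion, and $\eta\to0$ as $\kappa\to0$, uniformly in $\phi$, with continuous diffusion.

By symmetry the vertical stage then obeys (9) with $B$ in place of $A$. A diffusive pulse lowers $\Phi$ by at most $2\kappa$. Since $\Phi(\phi)\le\log\|\phi\|$, iterating from $\phi_0=\cos x$ gives (4).

It is enough to prove (9) for trigonometric polynomials. The general case follows by Fatou's lemma, because $\Phi(\phi')$ is bounded above. With $g_l=\hat\phi(1,l)$ and $G=G(A)$, the two modes that the shear affects are
$$g_l'=\sum_mG_{lm}e^{i(m-l)p}g_m,\qquad l=0,1. \tag{10}$$
In the continuous model all three modes carry a further factor $e^{-\kappa}$, which we absorb in $\eta$.

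### A. Useful Properties of a Dirac System

Take $\delta>0$, and let $\mathcal X$ be the space of functions $V(z)$ on $z\ge0$ with $e^{\delta z}V\in L^1\cap L^2$. For $V_1,V_2\in\mathcal X$, let $(f_+,h_+)$ solve
$$\partial_zf_+=-V_1h_+,\qquad \partial_zh_+=(2n+1)h_+-V_2f_+, \tag{11}$$
with $(f_+,h_+)\to(1,0)$ as $z\to\infty$. Define $(f_-,h_-)$ by exchanging $V_1$ and $V_2$. Form finite sums over integers $n\ge0$,
$$\begin{aligned}w_1&=\sum e^{-nz}\big(a_nf_+e^{inp}+b_nh_-e^{-i(n+1)p}\big),\\ w_2&=\sum e^{-nz}\big(a_nh_+e^{i(n+1)p}+b_nf_-e^{-inp}\big).\end{aligned} \tag{12}$$
We claim that for every constant $c$,
$$\mathbb E_p\log|(w_1,w_2,c)|_{z=0}\ \ge\ \log|(a_0,b_0,c)|-\frac12\int_0^\infty\big(z|V|^2+|V_1+\bar V_2|\big)\,dz, \tag{13}$$
where $|V|=\max(|V_1|,|V_2|)$.

By monotone convergence we may assume $c\ne0$. Put $\mathbf w=(w_1,\bar w_2,c)$ and $\mathcal D=-\partial_z+i\partial_p$. Equation (11) gives
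$$\mathcal D\mathbf w=e^{-ip}(V_1w_2,\ \bar V_2\bar w_1,\ 0).$$
Hence $|\mathcal D\mathbf w|\le|V||\mathbf w|$ and $|(\mathcal D\mathbf w,\mathbf w)|\le\frac12|V_1+\bar V_2||\mathbf w|^2$, where the product is linear in its first entry. With $\mathbf e=\mathbf w/|\mathbf w|$ and $N(z)=\mathbb E_p\,\mathrm{Im}(\partial_p\mathbf e,\mathbf e)$, we get
$$-\partial_z\,\mathbb E_p\log|\mathbf w|\ge N-\tfrac12|V_1+\bar V_2|.$$

Integration by parts gives $N'=2\,\mathbb E_p\,\mathrm{Im}(\partial_p\mathbf e,\partial_z\mathbf e)$. The components of the two derivatives along $\mathbf e$ are imaginary multiples of $\mathbf e$, so they do not contribute. The perpendicular components have the form $\mathbf v$ and $i\mathbf v-\mathbf f$, with $|\mathbf f|\le|V|$. Therefore
$$N'\le2\,\mathbb E_p\big(-|\mathbf v|^2+|\mathbf v||V|\big)\le\tfrac12|V|^2.$$
As $z\to\infty$ we have $\mathbf w\to(a_0,\bar b_0,c)$ and $N\to0$. Two integrations give (13).

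### B. Pulsed Diffusion

Take $V_2=-V_1=Ae^{-z}$, and call this pair $V^0$. By the Bessel recurrences, the solutions of (11) are $(f_\pm,h_\pm)=(f,\pm h)$, where
$$(f,h)=\Gamma(n+1)\,(R/2)^{-n}\big(J_n(R),\,J_{n+1}(R)\big),\qquad R=Ae^{-z}. \tag{14}$$
Choose $a_n=g_{1+n}(A/2)^n/n!$ and $b_n=g_{-n}(-A/2)^n/n!$. Then (12) at $z=0$ is exactly $(g_1',g_0')$. With $c=\hat\phi(0,1)$, inequality (13) becomes (9), since $\frac12A^2\int_0^\infty ze^{-2z}dz=A^2/8$. This proves the first bound in (4).

### C. Continuous Diffusion

Diffusion during the shear destroys the Bessel recurrences. Nor is it a small error in (10), since the high modes may be arbitrarily large compared with $g_0$ and $g_1$. We show that an *exact* representation (12) survives, with potentials close to $V^0$. This requires control of the columns of $G$ at complex wavenumbers.

Throughout, $\kappa$ is small, $r=A/2$ and $l\in\{0,1\}$. Constants are independent of $\kappa$ and locally uniform in $A$.

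#### 1. Complex wavenumbers

We construct functions $I_l(m)$ and $I_{l-1}(m)$, holomorphic for $\mathrm{Re}\,m>-1$, such that
$$I_j(m)=G_{jm}\ \text{ for integers }m\ge l,\qquad I_j(m)\to J_{m-j}(A)\ \text{ locally uniformly as }\kappa\to0. \tag{15}$$

Write $\mu=\kappa\nu^2$, $d_m=\kappa(\nu^2+m^2)$ and $\zeta_m=r^2/(d_md_{m+1})$. Consider the tridiagonal matrix with diagonal $d_{m+1},d_{m+2},\dots$, with $-r$ above the diagonal and $r$ below it. Let $\Theta(m)$ be its determinant after row $k$ is divided by $\kappa(m+k)^2$. Let $D(m)$ be its determinant after that row is divided by $d_{m+k}$. Expanding these Hill determinants gives
$$|\Theta-1|\le\prod_{k\ge1}\Big(1+\frac{|\nu|^2+2r/\kappa}{|m+k|^2}\Big)-1,\qquad |D-1|\le\exp\Big(\sum_{k\ge1}|\zeta_{m+k}|\Big)-1, \tag{16}$$
and $D(m-1)=D(m)+\zeta_mD(m+1)$. The function
$$\psi(m)=\frac{(r/\kappa)^m\,\Theta(m)}{\Gamma(m+1)^2}=\frac{(r/\kappa)^m\,D(m)}{\Gamma(m+1+i\nu)\,\Gamma(m+1-i\nu)} \tag{17}$$
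is entire of exponential type in $\nu$. It is the decaying solution of $r\psi(m-1)=d_m\psi(m)+r\psi(m+1)$. The rows of the resolvent $\mathcal R=(\mu-L)^{-1}$ obey this recurrence to the right of the diagonal. Hence $\mathcal R_{jm}=\mathcal R_{jl}\,\psi(m)/\psi(l)$ for $j\le l\le m$.

We work on lines $\mathrm{Re}\,\nu=\nu_0$ with $\kappa\nu_0^2$ large. In the $\mu$ plane these are parabolas surrounding the spectrum of $L$. On them $|d_k|\ge\kappa\nu_0^2$ for integer $k$, and the Neumann series gives
$$\mathcal R_{ll}=\frac{1+O(1/\kappa\nu_0^2)}{d_l},\qquad \frac{\mathcal R_{l-1,l}}{\mathcal R_{ll}}=\frac r\mu\big(1+O(1/\kappa\nu_0^2)\big). \tag{18}$$

For $|m|\le\nu_0/2$ we have $|m+k\pm i\nu|\ge\nu_0/2$. It follows that
$$|\zeta_{m+k}|\le\tfrac18,\qquad \sum_k|\zeta_{m+k}|\le C\kappa^{-2}\nu_0^{-3},\qquad |\partial_m\zeta_{m+k}|\le C|\zeta_{m+k}|/\nu_0.$$
The ratios $\beta_m=D(m-1)/D(m)$ satisfy $\beta_m=1+\zeta_m/\beta_{m+1}$, so they stay within $\frac14$ of $1$. Differentiating this recursion and summing gives $D\ne0$ and
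$$|\partial_m\log D(m)|\le C(\kappa\nu_0^2)^{-2}\qquad(|m|\le\nu_0/2). \tag{19}$$

Now define
$$I_j(m)=\frac1{2\pi i}\int e^\mu\,\mathcal R_{jl}\,\frac{\psi(m)}{\psi(l)}\,d\mu. \tag{20}$$
The Gaussian decay of $e^{\kappa\nu^2}$ makes the integral convergent and independent of $\nu_0$. At integers it is the resolvent formula for $e^L$.

To take the limit $\kappa\to0$, fix the parabola, so that $\nu_0\to\infty$, and keep $m$ bounded. The Gamma factors in $\psi(m)/\psi(l)$ give $\nu^{-2(m-l)}(1+o(1))$ uniformly. By (19) and Cauchy's estimate, $\log(D(m)/D(l))$ is bounded and is linear in $m$ up to $o(1)$. Thus $\psi(m)/\psi(l)\to\rho^{m-l}$, where
$$\rho=\lim\frac{\mathcal R_{l,l+1}}{\mathcal R_{ll}}=\frac{\sqrt{\mu^2+A^2}-\mu}{A}.$$
Also $\mathcal R_{jl}\to\rho^{l-j}/\sqrt{\mu^2+A^2}$. By dominated convergence, (20) tends to the inverse Laplace integral for $J_{m-j}(A)$. This proves (15).

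#### 2. Large wavenumbers

Let $\sigma_l=I_{l-1}/I_l$. We claim that there are $M$ and numbers $c_l=O(\kappa)$ such that
$$I_l(m)\ne0,\qquad|\sigma_l(m)-c_l|\le C|m|^{-3/5}\qquad(\mathrm{Re}\,m>-1,\ |m|\ge M). \tag{21}$$

Put $s=\kappa(m+1)=s_1+is_2$ and $\theta=\kappa\nu=a+iy$. Then $s_1>0$, and by conjugation we may take $s_2\ge0$. The large parameter is $\Lambda=\min(|s|,1)/\kappa$. By (17), (18) and Stirling's formula, $I_l$ is a nonzero multiple of
$$\int e^{\Psi(\theta)/\kappa}\,\theta^{2l}(s+i\theta)^{1/2}(s-i\theta)^{1/2}H(\theta)\,d\theta, \tag{22}$$
where, with principal branches,
$$\Psi=\theta^2-\pi\theta-(s+i\theta)\log(s+i\theta)-(s-i\theta)\log(s-i\theta).$$
The factor $H$ equals $D(m)/D(l)$ times $\exp O(1/\Delta+1/\kappa\nu_0^2+1/\nu_0)$. Here $\Delta$ is the distance of $m+1-i\nu$ from the negative real axis.

*Descent along vertical lines.* On any line with $a>0$,
$$\partial_y\mathrm{Re}\,\Psi=-2y+\ell(y),\qquad \ell(y)=\frac12\log\Big(1+\frac{4(as_2-s_1y)}{(s_1+y)^2+(s_2-a)^2}\Big).$$
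We have $\ell\ge0$ for $y\le0$, and $\max(\ell,0)$ is nonincreasing for $y\ge0$. So the derivative has a single zero $y_*(a)\ge0$. Its modulus is at least $2|y-y_*|$ for $y\ge0$, and at least $2|y|$ for $y\le0$. Hence
$$\mathrm{Re}\,\Psi(a+iy)\le\mathrm{Re}\,\Psi(a+iy_*)-\tfrac12(y-y_*)^2. \tag{23}$$

*The saddle.* Along $y=y_*(a)$ consider
$$\mathrm{Re}\,\Psi'=2a-\pi+\arg(s+i\theta)-\arg(s-i\theta).$$
It is continuous and tends to $-\pi$ as $a\to0$. The difference of arguments lies in $(-\pi/2,3\pi/2)$, and its sine has the sign of $as_1+s_2y>0$. So $\mathrm{Re}\,\Psi'>0$ at $a=\pi/2$, and there is a saddle $\theta_*$ with $0<a<\pi/2$.

Exponentiating $\Psi'=0$ gives $\theta_*\tan\theta_*=s$. Since $s_1>0$, we have $y_*\sinh2y_*<a\sin2a$, and so $0\le y_*<a$. On this triangle the saddle equation yields
$$a^2\asymp|\theta_*|^2\asymp\kappa\Lambda,\qquad|s\pm i\theta_*|\asymp|\theta_*/\cos\theta_*|\ge c\max(|\theta_*|,|s|).$$
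Thus $\Psi''=2+2s/(s^2+\theta^2)$ is bounded on a disc of radius $c|\theta_*|$ about $\theta_*$. By (23), $\mathrm{Re}\,\Psi''(\theta_*)\ge1$.

We integrate along the vertical line through $\theta_*$, with $y=y_*+\sqrt\kappa\,u$. If $|s_2-a|<\kappa$, we first move the line right by $2\kappa$, so that $\Delta\ge1$ everywhere. By the derivative bound above, this moves $y_*$ by $O(\kappa)$. In either case $|e^{(\Psi-\Psi(\theta_*))/\kappa}|\le Ce^{-u^2/4}$. For bounded $u$ we have $\Delta\ge c\nu_0\to\infty$.

*The amplitude.* If $|m|\le\nu_0/2$, then $|m|\asymp\Lambda$ and (19) gives $D(m)/D(l)=1+O(1/\Lambda)$. Otherwise $|s|\ge ca$, which forces $a\ge c'$. In that case $|d_{m+k}|\ge a|m+k-i\nu|$, and (16) gives $D(m)=1+O(1/\Delta)$ and $D(l)=1+O(\kappa)$. So $H$ is bounded on the line, and it tends to $1$ for bounded $u$ as $\Lambda\to\infty$.

The algebraic factors in (22), divided by their values at $\theta_*$, also tend to $1$ and are bounded by $C(1+|u|)^3$. By dominated convergence the normalized integral is $\sqrt{2\pi/\Psi''(\theta_*)}+o(1)$, uniformly in $s$. This is bounded away from zero, so $I_l\ne0$. Inserting the extra factor from (18) gives
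$$\sigma_l(m)=r\kappa\,\theta_*^{-2}\big(1+O(\Lambda^{-1/2})\big). \tag{24}$$

*Three ranges of $m$.* For $|m|\ge\kappa^{-5/2}$ we use instead the line $\theta=\pi/2+i\sqrt\kappa\,u$ and the first form of (17). Then $I_l$ is proportional to $\int e^{-u^2}\theta^{2l}(1+O(\kappa))\,\Theta\,du$, in which only $\Theta$ depends on $m$. By (16), $|\Theta-1|\le Ce^{u^2/2}/(\kappa^2|m|)$. The integrand of $I_{l-1}$ has an extra factor $O(\kappa)$, independent of $m$. Hence $\sigma_l$ has a limit $c_l$ at infinity, and
$$|\sigma_l-c_l|\le C/(\kappa|m|)\le C|m|^{-3/5}.$$

For $|m|\ge\kappa^{-1}$ the saddle equation gives $\theta_*=\pi/2+O(1/|s|)$. Then (24) reads $\sigma_l=4r\kappa/\pi^2+O(|m|^{-1}+\kappa^{3/2})$, and in particular $c_l=4r\kappa/\pi^2+O(\kappa^{3/2})$. This gives (21) for $\kappa^{-1}\le|m|\le\kappa^{-5/2}$.

Finally, for $M\le|m|\le\kappa^{-1}$ both $\sigma_l$ and $c_l$ are $O(1/|m|)$. This completes the proof of (21).

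#### 3. Recovering the potentials

We remove the constants $c_l$ by setting
$$w_1=g_1'+c_0e^{-ip}g_0',\qquad w_2=g_0'-c_1e^{ip}g_1'. \tag{25}$$
This changes the norm of the pair by a factor $1+O(\kappa)$. Use the symmetry $G_{-l,-m}=(-1)^{l+m}G_{lm}$ in (10). Then (25) has the form (12) at $z=0$, with $(f_\pm,h_\pm)$ replaced by
$$v_+=\varphi_1\,(1+c_0\sigma_1,\ \sigma_1-c_1),\qquad v_-=\varphi_0\,(1+c_1\sigma_0,\ c_0-\sigma_0).$$
Here $I_l$ and $\sigma_l$ are evaluated at $m=l+n$. The coefficients are $a_n=g_{1+n}I_1/\varphi_1$ and $b_n=(-1)^ng_{-n}I_0/\varphi_0$, and the normalizations $\varphi_l(n)$ are chosen as follows.

Pick $0<\delta<\frac14$ so that $n\mapsto J_n(A)$ has no zero on the boundary of $\Omega=\{\mathrm{Re}\,n>-\frac12-\delta\}$. It has finitely many zeros in $\Omega$, since $f=1+O(1/|n|)$ in (14). Let $\mathcal P$ and $\mathcal P_l$ be the monic polynomials with the zeros in $\Omega$ of $J_n(A)$ and of $I_l(l+n)$. By (15), (21) and Hurwitz's theorem, they have equal degrees and $\mathcal P_l\to\mathcal P$. Set
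$$\varphi_l=\frac{f|_{z=0}\ \mathcal P_l}{(1+c_0c_1)\,\mathcal P}.$$

Then $v_\pm$ are holomorphic in $\Omega$ and converge locally uniformly to $v^0_\pm=(f,\pm h)|_{z=0}$. By (21),
$$|v_\pm-(1,0)|\le C(1+|n|)^{-3/5}\quad\text{on }\bar\Omega.$$
This bound is square integrable on vertical lines, so $v_\pm-v_\pm^0\to0$ in the Hardy space $H^2(\Omega)$. Also $I_l/\varphi_l\to1$ at $n=0$.

Let $\hat{\mathcal X}$ be the space of transforms $\int_0^\infty e^{-(2n+1)z}V\,dz$ with $V\in\mathcal X$. It is a Banach algebra. By the Paley–Wiener theorem, $H^2(\Omega)$ corresponds to $e^{2\delta z}V\in L^2$, so it embeds continuously in $\hat{\mathcal X}$. We now solve the inverse scattering problem
$$\mathcal F_\pm(V,v):=\det\big(v_\pm,\ (f_\pm,h_\pm)|_{z=0}\big)=0 \tag{26}$$
near $(V^0,v^0)$. We use the standard linearization by squared eigenfunctions [16].

Iterating (11) expresses $f_\pm-1$ and $h_\pm$ at $z=0$ as sums of integrals over $0<z_1<\dots<z_k$. Each integrand contains $k$ potentials and the factor $e^{-(2n+1)(z_k-z_{k-1}+\cdots\pm z_1)}$. With the other variables fixed, the $z_k$ integral is the transform of a truncated left translate of a potential. Such a translate has no larger norm in $\mathcal X$. The $k$th term therefore has norm at most $\|V\|^k/(k-1)!$, and $\mathcal F$ is an analytic map into $\hat{\mathcal X}^2$.

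Differentiating $e^{-(2n+1)z}(f_+\delta h_+-h_+\delta f_+)$ in $z$ gives the derivative in $V$ at $(V^0,v^0)$:
$$\delta\mathcal F_+=\int_0^\infty e^{-(2n+1)z}\big(f^2\,\delta V_2-h^2\,\delta V_1\big)\,dz.$$
For $\delta\mathcal F_-$ the indices $1$ and $2$ are exchanged. In the power series of (14) insert
$$\frac1{(n+1)\cdots(n+j+1)}=\frac2{j!}\int_0^\infty e^{-(2n+1)y}\,e^{-y}(1-e^{-2y})^j\,dy.$$
This shows that $f-1$ and $h$ are transforms of kernels bounded by $Ce^{-z-y}$. Hence $f^2-1$ and $h^2$ are transforms of kernels bounded by $Ce^{-(z+y)/2}$.

Up to an exchange of components, the derivative is thus the transform of $(1+K)\delta V$, where
$$|K\delta V(y)|\le Ce^{-y/2}\int_0^y|\delta V|\,dz.$$
This gives $\|K^k\|\le C^k/(k-1)!$, so $1+K$ is invertible. The implicit function theorem now provides a solution $V$ of (26), with $V\to V^0$ in $\mathcal X^2$ as $\kappa\to0$.

A solution of (11) never vanishes, so (26) makes $v_\pm$ a multiple of $(f_\pm,h_\pm)|_{z=0}$ at each integer $n\ge0$. At $n=0$ the multiplier tends to $1$. Hence (25) is exactly of the form (12), with $a_0=(1+o(1))g_1$ and $b_0=(1+o(1))g_0$. Neither the potentials nor these factors depend on $g$.

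The integral in (13) is continuous on $\mathcal X^2$, so (13) gives (9) with $\eta\to0$. The same argument applies if the amplitude tends to $A$ along with $\kappa\to0$, which gives local uniformity. This proves (I).

## IV. Discussion

The first part of the paper showed that a finite decay rate leads to normal scaling of the moments. Outside a countable set of amplitudes, it also leads to a single eigenmode that attracts every initial field exponentially fast. This gives a precise form, and a proof, to the statistical eigenmode of [3].

The second part showed that the decay rate is finite, and bounded independently of the diffusivity. For Eq. (1), the energy identity shows that the time average of $\|\nabla\phi\|^2/\|\phi\|^2$ equals $\lambda/2\kappa$ whenever (II) applies. By (4) this average is at most $(A^2+B^2+o(1))/16\kappa$. In this mean square sense the filaments are no thinner than a constant times $\kappa^{1/2}$. For the flows covered by the lower bound of [6], their width is therefore exactly of the Batchelor order.

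Several questions remain open. We have not identified the exceptional amplitudes in (III), and there may be none. We have not shown that the attraction rate in (5) is uniform in $\kappa$. The instantaneous pdf is shown to be statistically stationary, which is weaker than being constant in time. The relation $\alpha_n=n\lambda$ concerns single realizations, and ensemble averaged moments may scale differently [17]. Finally, Section III uses the fact that a sine shear couples only neighbouring modes, so other shear profiles would need a further argument.
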